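\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,enumerate}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remarks}{Remarks}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\lE}{\mathbb E^{\log}}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\UU}{\mathbb U}
\newcommand{\hZ}{\widehat{\mathbb Z}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\bP}{\mathbf P}
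\newcommand{\one}{\mathbf 1}
\newcommand{\an}{\mathfrak a}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Prime factors of consecutive integers]{Prime factors of consecutive integers: independence in total variation and the Chowla property without multiplicativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, under logarithmic averaging, the numbers of prime factors of $k$ consecutive integers are asymptotically independent in total variation. This remains true jointly with their exact prime factors in a wide middle range, and it gives the logarithmic form of the strong conjecture of Charamaras and Richter for every $k$. The proof passes through a version of the Chowla conjecture without multiplicativity. We show that it holds for all bounded aperiodic functions of $\Omega(n)$ and of the prime factors of $n\leq N$ exceeding $z$ if and only if $z$ grows faster than every power of $\log N$. The logarithmically averaged conjectures of Chowla and Sarnak follow as special cases. The main arithmetic input is the recently obtained zero-free half-plane for Dirichlet $L$-functions.
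\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Main results}
Let $\Omega(n)$ be the number of prime factors of $n$, counted with multiplicity. The factorizations of neighbouring integers are expected to be independent, apart from the constraints imposed by small primes. The Chowla conjecture asserts this for one bit of information, the Liouville function $(-1)^{\Omega(n)}$. It implies the conjecture of Sarnak~\cite{Sa} that the M\"obius function is orthogonal to all sequences of zero entropy.

For logarithmic averages, Tao~\cite{Tao16} proved the Chowla conjecture for two shifts, and Tao and Ter\"av\"ainen~\cite{TT18} for an odd number of shifts. The case of two shifts is now known for ordinary averages~\cite{O2}. Frantzikinakis and Host~\cite{FH18,FH21} showed that Furstenberg systems of bounded multiplicative functions are built from Bernoulli systems and nilsystems, and deduced the logarithmic Sarnak conjecture for systems with countably many ergodic measures. Their work leaves open whether the nilsystems really occur for the Liouville function.

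We show that they do not, and that far more than one bit of each factorization is independent of the others. Call a quantity $z=z(N)$ \emph{superpolylogarithmic} if $\log z/\log\log N\to\infty$. Throughout, $T\leq N$ is superpolylogarithmic and
$$
\lE_n F(n):=\Big(\sum_{N/T<n\leq N}\frac1n\Big)^{-1}\sum_{N/T<n\leq N}\frac{F(n)}{n}.
$$
The choice $T=N$ gives the usual logarithmic average. All functions may depend on $N$, and $\UU$ denotes the closed unit disc.

For $z\leq y$ let $n_{(z,y]}$ be the largest divisor of $n$ composed of primes in $(z,y]$, and put
$$
\an(n):=\big(\Omega(n),\,n_{(z,y]}\big)\in\Sigma:=\Z\times\N.
$$
Let $\nu$ be the law of $\an(\prod_{p\leq N}p^{\xi_p})$, where the $\xi_p$ are independent and $\xi_p=j$ with probability $(1-1/p)p^{-j}$. This is the model of Kubilius, taken over \emph{all} primes up to $N$.

\begin{theorem}\label{T:TV}
Let $z$ be superpolylogarithmic and $z\leq y=N^{o(1)}$. Fix $a,q\in\N$ and distinct $h_1,\ldots,h_k\in\Z$. Then, uniformly over all functions $\Phi\colon\Sigma^k\to\UU$,
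$$
\lE_n\,\one_{n\equiv a\,(q)}\,\Phi\big(\an(n+h_1),\ldots,\an(n+h_k)\big)=\frac1q\int\Phi\,d\nu^{\otimes k}+o(1).
$$
\end{theorem}

Let $\pi_j(N)$ be the proportion of $n\leq N$ with $\Omega(n)=j$. Ignoring the second coordinate gives a local limit theorem.

\begin{corollary}\label{C:LLT}
For all distinct $h_1,\ldots,h_k\in\Z$,
$$
\sum_{j_1,\ldots,j_k\geq0}\Big|\lE_n\prod_{i=1}^k\one_{\Omega(n+h_i)=j_i}-\prod_{i=1}^k\pi_{j_i}(N)\Big|\longrightarrow0.
$$
The same holds if prime factors are counted without multiplicity.
\end{corollary}

\begin{remarks}
$\bullet$ Corollary~\ref{C:LLT} is the logarithmic variant of the stronger of the independence conjectures of Charamaras and Richter~\cite{CR}. They proved the logarithmic variant of the weaker one, which concerns product test functions, for $k=2$. For $k=2$ there are also precise local results of Tao and Ter\"av\"ainen~\cite{TT25}.

$\bullet$ No structure is assumed of $\Phi$. For instance, the parity of $\Omega(n)$ cannot be predicted by any rule that is given $\Omega(n+1),\ldots,\Omega(n+k)$ and every prime factor of $n,\ldots,n+k$ in $(z,y]$.
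\end{remarks}

The proof requires correlations of functions that are not multiplicative.

\begin{definition}
A function $F\colon\N\to\UU$ is \emph{$z$-stable} if $F(pn)=F(p'n)$ for all $n$ and all primes $p,p'\leq z$. It is \emph{aperiodic} if for all fixed $a,q\in\N$
$$
\lE_x\Big|\frac1x\sum_{n\leq x,\ n\equiv a\,(q)}F(n)\Big|\longrightarrow0.
$$
\end{definition}

Thus a $z$-stable function is an arbitrary function of $\Omega(n)$ and of the part of $n$ composed of primes exceeding $z$. We determine exactly when such functions have the Chowla property.

\begin{theorem}\label{T:stable}
\begin{enumerate}[(i)]
\item Let $z$ be superpolylogarithmic, let $F_1,\ldots,F_k$ be $z$-stable, and let $F_1$ be aperiodic. Then for all fixed $a,q\in\N$ and distinct $h_1,\ldots,h_k\in\Z$,
$$
\lE_n\,\one_{n\equiv a\,(q)}\,F_1(n+h_1)\cdots F_k(n+h_k)\longrightarrow0.
$$
\item If $z\leq(\log N)^C$ for a fixed $C$, then this fails for some such functions, already for $k=2$ and $T=N$.
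\end{enumerate}
\end{theorem}

\begin{remarks}
$\bullet$ Taking every $F_i$ to be the Liouville function gives the logarithmically averaged Chowla conjecture in all orders. Hence its only Furstenberg system in the sense of \cite{FH21} is the uniform Bernoulli system, and it has all $2^k$ sign patterns of length $k$. The M\"obius case follows by approximating the indicator of the square-free integers by periodic functions.

$\bullet$ Patterns in sets that are almost invariant under each \emph{fixed} prime were studied by Hildebrand and in~\cite{TT19}. Hildebrand's conjecture on such sets is false~\cite{Mc}. Theorem~\ref{T:stable} identifies how much exact invariance forces independence.
\end{remarks}

\begin{theorem}\label{T:Sarnak}
Let $z$ be superpolylogarithmic and let $F$ be $z$-stable and aperiodic. Let $(Y,R)$ be a topological dynamical system of zero entropy and $g\in C(Y)$. Then
$$
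\sup_{y\in Y}\big|\lE_n\,F(n)\,g(R^ny)\big|\longrightarrow0.
$$
\end{theorem}

By the same periodic approximation, this contains the logarithmically averaged Sarnak conjecture. All these results rest on the following statement about Gowers norms in short intervals.

\begin{theorem}\label{T:structure}
Let $z$ be superpolylogarithmic, let $F$ be $z$-stable, and suppose that $n\mapsto F(4n)$ is aperiodic, as is the case if $F$ is. If $(\log N)^c\leq L\leq(\log N)^C$ for fixed $c,C>0$, then for every $k$
$$
\lE_x\,\|F\|_{U^k(x,x+L]}\longrightarrow0.
$$
\end{theorem}

For the Liouville function this was known for $L\geq N^\ve$~\cite{MRTTZ}. For $k=2$ it was known for $L\geq\exp((\log N)^{2/5+\ve})$~\cite{Pi}, and for superpolylogarithmic $L$ under the generalized Riemann hypothesis~\cite{W3}.

We use the zero-free half-plane of the recent preprint~\cite{O1}, stated as Theorem~\ref{T:QRH}, as a black box. It enters only through Lemmas~\ref{L:spectral} and~\ref{L:expansion}.

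\subsection{Proof strategy}
Let $D_P\varphi(n)$ be the average of $\varphi(pn)$ over the primes $P<p\leq2P$. Suppose that a stable function correlates with a function $\varphi$ that is a nilsequence on each interval of length $L$. Then $D_P\varphi$ is not small, for a prime scale $P$ much smaller than $L$.

In Section~\ref{S:lifting} we show that the correlation can be moved to intervals of length $LP^r$, for any fixed $r$. These are long enough to accommodate a second prime scale $P'\geq(\log N)^{1000}$. In Section~\ref{S:structure} we show that $D_{P'}$ destroys everything except periodic and slowly varying behaviour. For this we extend the nilsequences from $\Z$ to a much finer lattice without changing their mutual correlations. There, a closed walk in the graph of correlations forces each nilsequence to be slowly varying times periodic, and $D_{P'}$ is diagonalized by Mellin transforms and Dirichlet characters.

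Closed walks, and the use of Goursat's lemma for correlated nilsequences, come from \cite{MRT,MRTTZ}. Lifting linear phases to larger scales, and using expansion to lift almost all relations at once, are ideas of Walsh~\cite{W1,W3}, developed further by Pilatte~\cite{Pi}. What is added here is the passage between two prime scales, a lifting procedure for nilsequences that preserves correlations, and a conclusion that does not use multiplicativity.

Theorem~\ref{T:stable}(i) follows by the entropy decrement argument of Tao~\cite{Tao16,Tao17}. It gives Theorem~\ref{T:TV} for product functions $\Phi$, which leaves test functions of small cut norm. A bias for one of these would repeat on about $H\log H$ dilated patterns inside a block of $H$ integers. For independent data this has probability $\exp(-cH\log H)$. But the prime factors that a sieve cannot control have only $\exp(O(H\log\log H))$ ways to influence the block.

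\subsection{Further remarks and conjectures}
We do not remove the logarithmic averaging. Nor does Corollary~\ref{C:LLT} give an asymptotic formula for each individual $(j_1,\ldots,j_k)$. We expect that the sizes of all the large prime factors can also be recorded.

\begin{conjecture}
Let $w\to\infty$, and let $\tau(n)$ be the multiset of the numbers $\lfloor\log p\rfloor$, where $p>w$ runs over the prime factors of $n$. For $n$ uniform in $[1,N]$, the law of $(\tau(n+1),\ldots,\tau(n+k))$ is within $o(1)$, in total variation, of the product of its marginals.
\end{conjecture}

\subsection{Notation}
We write $\CL:=\log N$. A quantity is \emph{polylogarithmic} if it lies between $\CL^c$ and $\CL^C$ for fixed $c,C>0$. Given $P$, the set of primes in $(P,2P]$ is denoted by $\CP$. For a map $g$ on $\R$ we put $\sigma_rg(t):=g(rt)$. The profinite integers $\hZ$ carry Haar probability measure.

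\section{Background in number theory and nilsequences}

\subsection{Conventions regarding averages}
Discarding a set of weight $o(1)$, we assume $N/T\geq\exp(\sqrt\CL)$. It suffices to prove our limit statements along an arbitrary nonprincipal ultrafilter, and we take all limits in this sense. Objects depend on $N$ unless they are called \emph{fixed}. An object ranging over a fixed finite set may be regarded as fixed.

Let $\CH$ be the Hilbert space of functions with $\lE_n|F(n)|^2=O(1)$, with inner product $\langle F,G\rangle:=\lim\lE_nF(n)\overline{G(n)}$, modulo null vectors. For bounded $F$ and $d\leq\CL^{O(1)}$ we have
\begin{equation}\label{E:dilate}
\lE_nF(dn)=\lE_n\,d\,\one_{d\mid n}F(n)+o(1).
\end{equation}
Let $\CM\subset\CH$ be the closed span of the functions $\one_{n\equiv a\,(q)}\,c(\lfloor m\log n\rfloor)$, with $a,q,m$ fixed and $c$ bounded. By partial summation, aperiodic functions are orthogonal to $\CM$. Refining $m$ shows that $D_P$ maps these generators into $\CM$.

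\subsection{Results about primes}

\begin{theorem}[\cite{O1}]\label{T:QRH}
No Dirichlet $L$-function has a zero with real part greater than $7/8$.
\end{theorem}

Let $\mu_P$ be the probability measure on $[\log P,\log2P]$ with density proportional to $e^v/v$. Let $P\geq\CL^{1000}$ be polylogarithmic, and let $|\tau|$ and the conductor of the primitive character $\chi$ be at most $\exp(\CL^3)$. By Theorem~\ref{T:QRH}, the explicit formula evaluates $\sum_{n\leq x}\Lambda(n)\chi(n)n^{i\tau}$, for $x\asymp P$, with error $O(P^{7/8}\CL^6)$. Hence
\begin{equation}\label{E:primesum}
\E_{p\in\CP}\,\chi(p)p^{i\tau}=\one_{\chi=1}\int e^{i\tau v}\,d\mu_P(v)+O(P^{-1/10}).
\end{equation}

We need the Kubilius model with explicit dependence on the number of shifts.

\begin{lemma}\label{L:Kubilius}
Fix $H,u\in\N$ and a multiple $W$ of $(2H)!$. Let $n$ be uniform on the intersection of a residue class modulo $W$ with an interval of length $X\to\infty$. The joint law of the valuations $v_p(n+j)$, for $1\leq j\leq H$, $p\nmid W$, $p\leq X^{1/u}$, is within
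$$
O\big(H/u+e^{O(H)-u/4}\big)+o(1)
$$
in total variation of their law for a random $n\in\hZ$.
\end{lemma}

\begin{proof}
Let $s_j$ be the part of $n+j$ composed of these primes. In the $\hZ$ model, Markov's inequality for $\sum_j\log s_j$ shows that $s_1\cdots s_H\leq X^{1/4}$ with probability $1-O(H/u)$. Prescribing such a tuple is a sieve problem in a progression of modulus $Ws_1\cdots s_H$, with sifting densities at most $H/p\leq1/2$. The fundamental lemma \cite[Lemma~6.3]{IK}, with dimension $2H$ and level $X^{1/4}$, gives the model probability with relative error $O(e^{O(H)-u/4})+o(1)$. Summing over the tuples proves the lemma.
\end{proof}

We also use a standard consequence of the Gowers uniformity of the $W$-tricked primes \cite{GT10,GT12b,GTZ} and the generalized von Neumann inequality; see \cite{Tao17,TT18}.

\begin{lemma}\label{L:vN}
Fix $k\geq2$, $b,q\in\N$, $\delta>0$, and distinct integers $h_1,\ldots,h_k\in[0,h]$. There is $c>0$ such that, for large $P$ and any $f_1,\ldots,f_k\colon\Z\to\UU$,
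$$
\Big|\E_{p\in\CP}\one_{p\equiv b\,(q)}\,\E_{1\leq n\leq P}\prod_{i=1}^kf_i(n+ph_i)\Big|\geq\delta
\quad\Longrightarrow\quad\|f_1\|_{U^k(0,(2h+1)P]}\geq c.
$$
\end{lemma}

\subsection{Polynomial maps}
Let $G/\Gamma$ be a fixed nilmanifold, with $G$ connected and simply connected. Fix a rational basis of its Lie algebra $\mathfrak g$ adapted to the lower central series $\mathfrak g=\mathfrak g_0=\mathfrak g_1\supset\mathfrak g_2\supset\cdots$. In these coordinates
$$
c_0\Z^{\dim G}\subset\log\Gamma\subset c_0^{-1}\Z^{\dim G}
$$
for a fixed $c_0\in\N$. A map $g\colon\R\to G$ is \emph{polynomial} if $\log g$ is a polynomial, and degrees are always bounded. For a large fixed $s$, all the maps in any one argument lie in the nilpotent Lie group $\bP$ with Lie algebra $\bigoplus_{j\geq0}\mathfrak g_{\lceil j/s\rceil}t^j$.

By the \emph{coefficients} of $g$ we mean those of $\log g$. If they are rational, their least common denominator is the \emph{denominator} of $g$. We call $g$ \emph{$\ell$-integral} if the prime $\ell$ does not divide it. We call $g$ \emph{$M$-bounded} on an interval $I$ if $|\log g|\leq M$ on $I$.

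By the Baker--Campbell--Hausdorff formula, products, inverses, and fixed rational homomorphisms preserve each of the following: being bounded on $I$, having bounded denominator, and being $\ell$-integral for a large prime $\ell$. The same formula shows that if $\lambda$ has denominator $d$, then $n\mapsto\lambda(n)\Gamma$ has a period $O(d^{O(1)})$. A map bounded on $I$ is bounded within distance $O(|I|)$ of $I$.

A \emph{horizontal character} is a continuous homomorphism $\chi\colon G\to\R$ with $\chi(\Gamma)\subset\Z$. We call $g$ \emph{$M$-generic} on $I$ if there is no nontrivial horizontal character of norm at most $M$ with
\begin{equation}\label{E:nongeneric}
\chi\circ g=\alpha+\beta,\qquad|\alpha|\leq M\text{ on }I,\qquad\beta\in\Z[t].
\end{equation}
We call $g$ \emph{generic} if it is $M$-generic for some $M\to\infty$. For a family of maps, the same $M$ is required throughout. Genericity is unaffected by factors of bounded denominator. If $d\in\N$ and $\sigma_dg$ is generic on $I/d$, then $g$ is generic on $I$.

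By the theorem of Green and Tao \cite[Theorem~2.9]{GT12a}, if $|I|\to\infty$ and $g$ is generic on $I$, then $g(n)\Gamma$ equidistributes on every subinterval of length $\gg|I|$ and every fixed progression. The same holds for any fixed lattice commensurable with $\Gamma$.

If \eqref{E:nongeneric} holds, choose a rational $X\in\mathfrak g$ with $\chi(\exp X)=1$. Then
\begin{equation}\label{E:factor}
g=\exp(\alpha X)\,g'\exp(\beta X),\qquad g'(\R)\subset\ker\chi.
\end{equation}
By iteration, every $g$ has a factorization $\ve g'\lambda$, where $\ve$ is bounded on $I$, $\lambda$ has bounded denominator, and $g'$ is generic in a fixed connected rational subgroup.

Maps $g,g'$ into $G,G'$ are \emph{$M$-related} on $I$ if
\begin{equation}\label{E:related}
g=\ve\,\phi(g')\,\lambda,
\end{equation}
where $\ve$ is $M$-bounded on $I$, $\lambda$ has denominator at most $M$, and $\phi\colon G'\to G$ is a rational isomorphism such that $d\phi^{\pm1}$ have height at most $M$. They are \emph{related} if this holds for a fixed $M$.

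\begin{lemma}\label{L:torsion}
Fix $M$. Let $g,g',I$ and $d\in\N$ be given, with $P\to\infty$ and $dP^2=o(|I|)$. Only $O_M(1)$ primes $\ell\in\CP$ with $\ell\nmid d$ admit an identity \eqref{E:related} in which $\ve,\phi$ are as above, $\sigma_{d\ell}\lambda$ has denominator at most $M$, and $\lambda$ is not $\ell$-integral.
\end{lemma}

\begin{proof}
The $M$-bounded maps on $I$ form a totally bounded family. If there are many such primes, then two of them, $\ell\neq\tilde\ell$, have the same $\phi$ and have $\tilde\ve^{-1}\ve$ uniformly close to the identity on $I$.

Let $t\in I\cap d\ell\tilde\ell\Z$, and write $\phi(g'(t))=b\gamma$ with $b$ bounded and $\gamma\in\Gamma$. Then
$$
b^{-1}\,\tilde\ve(t)^{-1}\ve(t)\,b=\gamma\,\tilde\lambda(t)\lambda(t)^{-1}\,\gamma^{-1}.
$$
The left side is close to the identity and the right side has bounded denominator, so both are the identity. The number of such $t$ is unbounded. Hence $\ve=\tilde\ve$ and $\lambda=\tilde\lambda$. But $\tilde\lambda$ is $\ell$-integral, a contradiction.
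\end{proof}

A Lipschitz function $\Psi$ on $G/\Gamma$ is \emph{basic} if $G$ is trivial, or if the centre of $G$ is one-dimensional and acts on $\Psi$ by a nontrivial character.

\begin{lemma}\label{L:corr}
Fix basic functions $\Psi,\Psi'$, a periodic function $w$, and $\delta>0$. Let $d$ be a positive integer whose prime factors all tend to infinity, and let $|I|/d\to\infty$. Suppose that $\sigma_dg,\sigma_dg'$ are generic on $I/d$. For an interval $J\subset I$ with $|J|\geq\delta|I|$, put
$$
C_m:=\E_{n\in J\cap m\Z}\,w(n)\Psi(g(n)\Gamma)\overline{\Psi'(g'(n)\Gamma')}.
$$
\begin{enumerate}[(i)]
\item If $g,g'$ are related on $I$, then $C_1=C_d+o(1)$.
\item There is $M$, depending only on the fixed data, such that $|C_1|,|C_d|\leq\delta$ unless $\sigma_dg,\sigma_dg'$ are $M$-related on $I/d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Use \eqref{E:related}. Cut $J$ into a fixed number of intervals on which $\ve$ is nearly constant, and into residue classes on which $w$ and $\lambda(n)\Gamma$ are constant. On each cell the summand is close to a Lipschitz function of $g'(n)\Gamma''$, for a fixed finite index subgroup $\Gamma''$ of $\Gamma'$. Both averages over the cell are close to its integral. The cells have asymptotically the same relative sizes in $\Z$ and in $d\Z$.

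(ii) It suffices to show that generic $g,g'$ with $|C_1|\geq\delta$ are related. A uniform $M$ then exists by compactness. The statement follows on applying this to $g,g'$ and to $\sigma_dg,\sigma_dg'$, since $\sigma_d$ preserves relations.

Factor $(g,g')$ in $G\times G'$, with generic part in a connected rational subgroup $K$. Both projections of $K$ are onto, since a proper connected rational subgroup is annihilated by a nontrivial horizontal character. Suppose that $K\cap(G\times\{1\})$ is nontrivial. It is connected and normal in $G$, so it contains the centre. Cut $J$ into cells as in (i). On each cell we integrate, over a nilmanifold of $K$, a function on which this centre acts by a nontrivial character. Thus $C_1=o(1)$, which is false. The same applies to $\{1\}\times G'$. So $K$ is the graph of a rational isomorphism, and \eqref{E:related} follows.
\end{proof}

\subsection{Local nilsequences}
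Let $L$ be polylogarithmic. Fix a Lipschitz function $\Psi$ on $G/\Gamma$ and a number $C$. Consider the functions for which every interval of length $L$ splits into at most $C$ intervals, on each of which the function has the form $\Psi(g(n)\Gamma)$. Let $\CA(L)$ be the linear span of all averages of such families, and let $\CN(L)$ be its closure in $\CH$. Then $\CA(L)$ is an algebra closed under conjugation, $\CM\subset\CN(L)$, and $D_P\CA(L)\subset\CA(L/P)$ when $L/P$ is polylogarithmic.

For fixed $m$, call the intervals $[jL/m,(j+1)L/m)$ \emph{windows}. A \emph{piece} is a function
\begin{equation}\label{E:piece}
\varphi(n)=\one_{n\equiv a_0\,(b_0)}\sum_{x\in B}\one_{I_x}(n)\,\Psi(g_x(n)\Gamma).
\end{equation}
Here $a_0,b_0,\Psi$ are fixed, $\Psi$ is basic, the $I_x$ are distinct windows, and the $g_x$ are generic on $I_x$.

\begin{lemma}\label{L:local}
\begin{enumerate}[(i)]
\item The pieces span a dense subspace of $\CN(L)$.
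\item If $P$ is polylogarithmic and $r$ is fixed, then $\|D_P^r\psi\|\leq\|\psi\|$ for $\psi\in\CA(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By random sampling, an average of bounded functions is close in $\CH$ to an average of boundedly many of them. After taking $m$ large, it remains to approximate functions \eqref{E:piece} with no assumption on $\Psi$ or $g_x$. We use induction on $\dim G$.

By Fourier approximation, we may assume that the centre acts on $\Psi$ by a character. If its kernel has positive dimension, pass to the quotient by the identity component of the kernel. Otherwise $\Psi$ is basic. Let $B_M$ be the union of the windows on which $g_x$ is not $M$-generic. These sets increase with $M$. So we can choose a fixed $M$, and $M^*\to\infty$ slowly, such that $B_{M^*}\setminus B_M$ has small measure. Off $B_{M^*}$ we have a piece. On $B_M$ apply \eqref{E:factor}, and subdivide the windows and residue classes so that the first factor is nearly constant and the last is constant modulo $\Gamma$. This gives boundedly many functions of the same kind on groups of smaller dimension.

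(ii) Put $w_r(n):=\E_{p_1,\ldots,p_r\in\CP}\,p_1\cdots p_r\one_{p_1\cdots p_r\mid n}$. By convexity and \eqref{E:dilate}, it suffices to show that $\lE_n(w_r-1)|\psi|^2=o(1)$.

Fix $s$ and $S\subset\{0,1\}^s$. Expand the average of $\prod_{\omega\in S}w_r(n+\omega\cdot h)$ over $n$ and over $h$ in a box with sides $\asymp L$. If no prime is shared by two vertices $\omega$, the average over $n$ is $1+o(1)$. Otherwise the primes take $r|S|-t$ distinct values with $t\geq1$, which has probability $O(|\CP|^{-t})$. The average over $n$ is then $O(P^t)$. It vanishes unless a shared prime divides the difference of the two vertices, which has probability $O(1/P+1/L)$ in $h$. These terms contribute $o(1)$.

Hence $w_r$ has mean $1+o(1)$, and $w_r-1$ has $U^s$ norm $o(1)$, in mean square over the intervals of length $L/m$, for every fixed $m$. A function with bounded $L^1$ norm and small Gowers norm does not correlate with nilsequences of bounded complexity (\cite[Corollary~11.6]{GT10} and \cite[Appendix~C]{GTZ}). Since $|\psi|^2\in\CA(L)$, letting $m\to\infty$ finishes the proof.
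\end{proof}

Consequently $D_P^r$ extends to a contraction on $\CN(L)$, and it maps $\CM$ into $\CM$.

\section{Lifting local nilsequences}\label{S:lifting}

In this section and in Section~\ref{SS:large}, $P$ and $L$ are polylogarithmic and $L\geq P^{20}$.

\subsection{Paths and lifts}
Consider finitely many pieces in $\CA(L)$. After subdivision their windows have the same length. A \emph{vertex} $x$ is one of these pieces together with one of its windows $I_x$. We count vertices whose windows lie at a given scale $Y\in[N/T,N]$, up to bounded factors, and put $V:=Y/|I_x|$. All estimates are uniform in $Y$, so they can be averaged over the dyadic scales.

A \emph{link} is a tuple $(x,x';p,q)$ with distinct $p,q\in\CP$ and $I_x/p\cap I_{x'}/q\neq\emptyset$. For each $x,p,q$ there are $O(1)$ links. Given a fixed $M$, a link is an \emph{$M$-edge} if $\sigma_pg_x$ and $\sigma_qg_{x'}$ are $M$-related, in either order, on one of these two intervals. For each edge we choose one relation and write it as
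\begin{equation}\label{E:edge}
g_x=\ve\,\phi(\sigma_{q/p}g_{x'})\,\sigma_{1/p}\lambda.
\end{equation}
Here $\ve$ is bounded on $I_x$ and $\lambda$ has bounded denominator. The reversed edge $(x',x;q,p)$ carries the inverse relation.

For $\ell\in\CP$, let $K_\ell$ be the group of $\ell$-integral elements of $\bP$. An \emph{$\ell$-lift} is a coset $\kappa\,\sigma_\ell K_\ell$ with $\kappa\in K_\ell$. Suppose that lifts are given for several primes $\ell$. By the Chinese remainder theorem they have a common representative $\kappa$ with coefficients in $c_0\Z$ and $\kappa(0)=1$. We always use such representatives. Then $g_x\kappa$ defines the same nilsequence as $g_x$ on $\Z$, and the lift specifies its extension to $\ell^{-1}\Z$.

An \emph{$\ell$-path of length $j$} from $x$ is a path $\pi$ of edges with labels $(p_1,q_1),\ldots,(p_j,q_j)$, where $q_j=\ell$ and no other label is $\ell$. Let $u$ be its endpoint. Composing \eqref{E:edge} gives
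\begin{equation}\label{E:path}
g_x=\ve\,\phi(\sigma_{\rho\ell}g_u)\,\lambda_\pi,\qquad\rho=\frac{q_1\cdots q_{j-1}}{p_1\cdots p_j}.
\end{equation}
The $i$th factor of $\lambda_\pi$ is a dilate by $q_1\cdots q_{i-1}/(p_1\cdots p_i)$ of a map of bounded denominator. So $\sigma_{p_1\cdots p_j}\lambda_\pi$ has bounded denominator, and $\lambda_\pi\in K_\ell$. The \emph{lift of $\pi$} is $\lambda_\pi^{-1}\sigma_\ell K_\ell$.

\begin{lemma}\label{L:consistent}
\begin{enumerate}[(i)]
\item For all but $o(V|\CP|^2)$ links, $\sigma_pg_x$ and $\sigma_qg_{x'}$ are generic on $I_x/p$.
\item Let $j,j'\leq5$. There are $O(V|\CP|^{2j+2j'-2})$ triples $(\ell,\pi,\pi')$ in which $\pi,\pi'$ are $\ell$-paths of lengths $j,j'$ from the same vertex with different lifts.
\end{enumerate}
\end{lemma}

The bound in (ii) saves a factor $|\CP|$ over the trivial one.

\begin{proof}
(i) Fix $M'$, and suppose that $\sigma_pg_x$ is not $M'$-generic. Then $\chi\circ g_x=\sigma_{1/p}\alpha+\sigma_{1/p}\beta$, with $\chi,\alpha,\beta$ as in \eqref{E:nongeneric}. Since $g_x$ is generic, $\sigma_{1/p}\beta$ is not $p$-integral. By Lemma~\ref{L:torsion} for the group $\R$, this happens for $O_{M'}(1)$ primes $p$. Let $M'\to\infty$ slowly.

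(ii) Equate the two expressions \eqref{E:path} and apply $\sigma_{1/\ell}$. We obtain
$$
\sigma_\rho g_u=\ve''\,\phi''(\sigma_{\rho'}g_{u'})\,\lambda'',\qquad\lambda''=\phi^{-1}\big(\sigma_{1/\ell}(\lambda_{\pi'}\lambda_\pi^{-1})\big).
$$
Here $\ve''$ is bounded on $I_u/\rho$, an interval of length $\asymp PL$. The lifts differ exactly when $\lambda''$ is not $\ell$-integral. If $d\leq(2P)^{10}$ is the product of the first labels of both paths, then $\sigma_{d\ell}\lambda''$ has bounded denominator.

Choose $u$ and the $2j+2j'-2$ labels other than $\ell$. This determines $\rho,\rho',d$ and leaves $O(1)$ choices for $u'$. Lemma~\ref{L:torsion} leaves $O(1)$ choices for $\ell$, and then there are $O(1)$ choices for the remaining vertices.
\end{proof}

\subsection{Passing to longer intervals}

\begin{proposition}\label{P:normal}
For every $f\in\CN(L)$,
$$
\sup\big\{|\langle D_P\varphi,f\rangle|\colon\varphi\in\CN(LP),\ \|\varphi\|\leq1\big\}\geq\|D_Pf\|.
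$$
\end{proposition}

\begin{proof}
Both sides are continuous in $f$, so we may assume that $f$ is a finite sum of pieces. Fix $\delta>0$, and then a large $M$.

For each vertex $x$ and $p\in\CP$, choose at random a $p$-path of length one from $x$, and let $\kappa_{x,p}$ represent its lift. If there is no such path, put $\kappa_{x,p}=1$. Suppose that $b(x,p)$ ordered pairs of these paths have different lifts. Then the expected number of paths whose lift differs from the chosen one is at most $b(x,p)^{1/2}$. By Lemma~\ref{L:consistent}(ii) and the Cauchy--Schwarz inequality, we can arrange that all but $O(V|\CP|^{3/2})$ edges have the chosen lift, in both orientations.

Put $h_{x,p}:=\sigma_{1/p}(g_x\kappa_{x,p})$. Define $f_p$ by replacing each piece \eqref{E:piece} of $f$ with
$$
\one_{n\equiv pa_0\,(b_0)}\sum_x\one_{pI_x}(n)\,\Psi(h_{x,p}(n)\Gamma).
$$
Then $f_p(pn)=f(n)$, and $\varphi:=\E_{p\in\CP}f_p$ belongs to $\CA(LP)$.

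For $p\neq q$, the intervals $pI_x$ and $qI_{x'}$ meet exactly when $(x,x';q,p)$ is a link. If it is an edge, then \eqref{E:edge} gives
$$
h_{x,p}=(\sigma_{1/p}\ve)\,\phi(h_{x',q})\,\lambda',\qquad
\lambda'=\phi(\sigma_{1/q}\kappa_{x',q})^{-1}\,(\sigma_{1/(pq)}\lambda)\,(\sigma_{1/p}\kappa_{x,p}).
$$
When the edge has the chosen lift at $x$, the map $\lambda'$ is $p$-integral. When the reversed edge has the chosen lift at $x'$, it is $q$-integral. When both hold, $\lambda'$ has bounded denominator, so $h_{x,p}$ and $h_{x',q}$ are related.

We now compare the averages of $f_p\overline{f_q}$ over $\Z$, over $q\Z$, and over $pq\Z$, one link at a time. Overlaps of relative length less than $\delta$ contribute $O(\delta)$. The exceptional links above, and those of Lemma~\ref{L:consistent}(i), contribute $o(1)$. On the other edges the three averages agree, by Lemma~\ref{L:corr}(i). On the other links all three are at most $\delta$, by Lemma~\ref{L:corr}(ii), provided $M$ is large. Averaging over $p,q$, we find that
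$$
\|\varphi\|^2,\qquad\langle D_P\varphi,f\rangle,\qquad\|D_Pf\|^2
$$
differ by $O_f(\delta)$. Let $\delta\to0$.
\end{proof}

\begin{corollary}\label{C:longer}
If $G\in\CH$ is not orthogonal to $D_P\CN(L)$, then for every fixed $r\geq1$ it is not orthogonal to $D_P^r\CN(LP^{r-1})$.
\end{corollary}

\begin{proof}
Suppose that this holds for $r$. Let $f\in\CN(LP^{r-1})$ represent the nonzero functional $\psi\mapsto\langle D_P^r\psi,G\rangle$. Since $\langle D_P^rf,G\rangle=\|f\|^2$, we have $D_Pf\neq0$. Proposition~\ref{P:normal} gives $\varphi\in\CN(LP^r)$ with $\langle D_P^{r+1}\varphi,G\rangle=\langle D_P\varphi,f\rangle\neq0$.
\end{proof}

\section{The structure of dilated local nilsequences}\label{S:structure}

The goal of this section is Theorem~\ref{T:structure}. Its remaining ingredient is the following result, proved in Section~\ref{SS:large}.

\begin{proposition}\label{P:large}
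If $P,L$ are polylogarithmic, $P\geq\CL^{1000}$, and $L\geq P^{20}$, then $D_P\CN(L)\subset\CM$.
\end{proposition}

\subsection{Proof of Theorem~\ref{T:structure}}
Suppose that the conclusion fails. Then $F$ has large Gowers norm on a positive proportion of the intervals of some partition into intervals of length $L$. The inverse theorem~\cite{GTZ} and the pigeonhole principle give $\varphi\in\CA(L)$ with $\langle\varphi,F\rangle\neq0$.

Put $G(n):=F(4n)$ and $A_PG(n):=\E_{p\in\CP}\,p\one_{p\mid n}G(n/p)$. Fix a small $\theta>0$. Let $A$ be the average of $A_P$ over $P=2^j\in[L^\theta,L^{1/20}]$, with weights proportional to $1/j$. Define $A'$ in the same way for $P'=2^j\in[L\CL^{1000},\CL^{1/\theta}]$. The functions $A1$ and $A'1$ have mean $1$ and variance $O(1/\log(1/\theta))$ in $\CH$. By stability,
$$
AA'G=F\cdot A1\cdot A'1.
$$
So for small $\theta$, the function $\varphi$ correlates with $AA'G$. By \eqref{E:dilate} there is $P\in[L^\theta,L^{1/20}]$ with $\langle D_P\varphi,A'G\rangle\neq0$.

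Choose a fixed $r$ with $LP^{r-1}\geq\CL^{20/\theta}$. Corollary~\ref{C:longer} gives $\psi\in\CA(LP^{r-1})$ with $\langle D_P^r\psi,A'G\rangle\neq0$. By \eqref{E:dilate} again, there is $P'\in[\CL^{1000},\CL^{1/\theta}]$ with
$$
\langle D_P^rD_{P'}\psi,G\rangle\neq0.
$$
But $D_{P'}\psi\in\CM$ by Proposition~\ref{P:large}, so $D_P^rD_{P'}\psi\in\CM$. This contradicts the aperiodicity of $G$. \qed

\subsection{Proof of Proposition~\ref{P:large}}\label{SS:large}
It suffices to treat one piece $\varphi$. Multiplying each $g_x$ on the right by an element of $\Gamma$, we may assume that $g_x(0)$ is bounded.

We consider the windows starting in one block $[Y,2Y)$. For a set $B$ of these, put $|B|:=\#B/V$, and let $\varphi_B$ be the corresponding part of $\varphi$. Write
$$
\|D_P\varphi_B\|_Y^2:=\frac PY\sum_n|D_P\varphi_B(n)|^2.
$$
The images of different dyadic blocks under $D_P$ have bounded overlap, so it suffices to obtain estimates that are uniform in $Y$. Put $\Xi:=\exp(\CL^2)$.

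\subsubsection{Three analytic lemmas}
For a function $f$ on $\R\times\hZ$, put
$$
f^\circ(v,a):=\int_{\hZ^\times}f(v,ua)\,du,\qquad S_Pf(v,a):=\int f(v+v',a)\,d\mu_P(v').
$$

\begin{lemma}\label{L:spectral}
Let $f$ be bounded and supported on $J\times\hZ$, where $J$ is an interval of bounded length. Suppose that $J$ splits into intervals of length at least $1/N$, on each of which $f$ is $\Xi^{O(1)}$-Lipschitz in $v$ and has a single period $\Xi^{O(1)}$ in $a$. Then
$$
\big\|\E_{p\in\CP}f(v+\log p,pa)-S_Pf^\circ(v,a)\big\|_{L^2(\R\times\hZ)}=o(1).
$$
\end{lemma}

\begin{proof}
Let $u_p\in\hZ^\times$ have component $1$ at $p$ and component $p$ at every other prime. Each period has $O(\CL^2)$ prime factors, so we may replace $pa$ by $u_pa$ with error $o(1)$.

Decompose $f$ under the unitary action of $\R\times\hZ^\times$, into frequencies $\tau$ and characters $\chi$. Only conductors $\Xi^{O(1)}$ occur. Translation in $v$ by at most $\Xi^{-C}$, for a large fixed $C$, changes $f$ by $o(1)$ in $L^2$. So the frequencies $|\tau|>\exp(\CL^3)$ carry mass $o(1)$. On the rest, the operator has multiplier $\E_p\chi(u_p)p^{i\tau}$. Since $\chi(u_p)=\chi(p)$ unless $p$ divides the conductor, the result follows from \eqref{E:primesum}.
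\end{proof}

\begin{lemma}\label{L:expansion}
There is an absolute constant $C_0$ such that, for every set $U$ of vertices, the number of links from $x$ to $U$ is at most $(C_0|U|+R_U(x))|\CP|^2$, where $V^{-1}\sum_xR_U(x)^2\ll P^{-1/5}$.
\end{lemma}

\begin{proof}
Choose an $N$-Lipschitz function $u\colon\R\to[0,1]$ with $\int u\ll|U|$, supported on an interval of bounded length, such that $u(\log t)=1$ whenever $t$ is within ten window lengths of a window of $U$. For every $t\in I_x$, the number of links is
$$
\ll|\CP|^2\,\E_{p,q\in\CP}\,u(\log t+\log q-\log p).
$$
Replace both prime averages by $\mu_P$. The result is $O(\int u)$. By Plancherel's theorem the error is $O(P^{-1/10})$ in $L^2$: use \eqref{E:primesum} for $|\tau|\leq N^2$, and the Lipschitz bound for larger $|\tau|$. Finally, average over $t\in I_x$.
\end{proof}

\begin{lemma}\label{L:units}
Let $W$ be a bounded periodic function on $\hZ$ that is invariant under $\hZ^\times$. For fixed $s\geq2$ and $\eta>0$, there is a bounded function $W'$ of bounded period with $\|W-W'\|_{U^s(\hZ)}\leq\eta$.
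\end{lemma}

\begin{proof}
The function $W$ depends only on the valuations $v_p(a)$. Let $W_1$ be its conditional expectation on those with $p\leq w$. A prime $p$ divides two given vertices of a random cube with probability $p^{-2}$. So the valuations at the primes $p>w$ of the different vertices are within $O_s(1/w)$, in total variation, of being independent. It follows that $\|W-W_1\|_{U^s}^{2^s}\ll_s1/w$. Take $w$ large, and truncate the remaining valuations.
\end{proof}

\subsubsection{Simultaneous lifts}
Let $e=(x,x';p,q)$ be an edge with $p,q\neq\ell$. We call $\ell$-lifts $\kappa_x,\kappa_{x'}$ \emph{compatible along $e$} if, in the notation of \eqref{E:edge},
\begin{equation}\label{E:compatible}
\phi(\sigma_{q/p}\kappa_{x'})^{-1}\,(\sigma_{1/p}\lambda)\,\kappa_x\in\sigma_\ell K_\ell.
\end{equation}
If $\pi'$ is an $\ell$-path from $x'$, then $\lambda_{e\pi'}=\phi(\sigma_{q/p}\lambda_{\pi'})\sigma_{1/p}\lambda$. Therefore the lifts of $\pi$ and $\pi'$ are compatible along $e$ exactly when $\pi$ and $e\pi'$ have the same lift.

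Fix $M_0$. Let $\deg(x,U)$ be the number of $M_0$-edges from $x$ to $U$, divided by $|\CP|^2$. Put $e(U,U'):=V^{-1}\sum_{x\in U}\deg(x,U')$.

\begin{lemma}\label{L:simultaneous}
For every $c>0$ there is $c'>0$ with the following property. Let $e(B,B)\geq c$, and fix $M\geq M_0$. Then there are $B_1\subset B$ with $e(B_1,B_1)\geq c'$, a set of $\lceil\CL^3\rceil$ primes $\ell\in\CP$, and $\ell$-lifts at the vertices of $B_1$, such that all but $o(V|\CP|^2)$ of the $M$-edges in $B_1$ are compatible for every one of these primes.
\end{lemma}

\begin{proof}
Repeatedly delete vertices of degree less than $c/4$. This leaves a set $B_0$ with minimum degree at least $c/4$ and $e(B_0,B_0)\geq c/3$.

Let $S_j(\ell)$ be the set of vertices from which there are at least $\tau_j|\CP|^{2j-1}$ $\ell$-paths of length $j$. The constants $\tau_1,\ldots,\tau_4>0$ will be chosen successively, depending only on $c$. For small $\tau_1$, each $x\in B_0$ lies in $S_1(\ell)$ for a proportion at least $2c_1$ of the primes $\ell$, where $c_1=c_1(c)>0$. Put $\eta:=\min(c_1,c/(48C_0))$.

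We first find $U,U'\subset B_0$, of sizes $\gg_c1$ and density $\rho:=e(U,U')/(|U||U'|)\geq c/3$, such that
\begin{equation}\label{E:regular}
e(Z,Z')\geq\tfrac12\rho|Z||Z'|\quad\text{if }Z\subset U,\ Z'\subset U',\ |Z|\geq\eta|U|,\ |Z'|\geq\eta|U'|.
\end{equation}
Start with $U=U'=B_0$. If \eqref{E:regular} fails, then one of the three other pairs formed from $Z,Z'$ and their complements has at least $\rho\eta^2|U||U'|/6$ more edge mass than density $\rho$ would give. Its sizes are bounded below, and its density is at least $\rho(1+\eta^2/6)$. Replace $(U,U')$ by this pair. By Lemma~\ref{L:expansion} these densities are at most $C_0+o(1)$, so the process stops after $O_c(1)$ steps.

Deleting vertices again, we find $U_1\subset U$ and $U_1'\subset U'$ with $e(U_1,U_1')\geq\rho|U||U'|/2$ and
$$
\deg(x,U_1')\geq\rho|U'|/4\quad(x\in U_1),\qquad\deg(x,U_1)\geq\rho|U|/4\quad(x\in U_1').
$$
Put $B_1:=U_1\cup U_1'$.

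A proportion at least $c_1$ of the primes $\ell$ satisfy $|S_1(\ell)\cap U'|\geq c_1|U'|$. Consider such an $\ell$. By \eqref{E:regular}, the set $Z:=U\setminus S_2(\ell)$ has $|Z|<\eta|U|$ if $\tau_2$ is small. Here and below, edges having $\ell$ as a label contribute only $O(1/|\CP|)$ to a degree. By Lemma~\ref{L:expansion}, we have $\deg(x,Z)\leq\rho|U|/8$ outside a set of size $O(P^{-1/5})$. Hence $|U_1'\setminus S_3(\ell)|\ll P^{-1/5}$ for small $\tau_3$. By Markov's inequality, $|U_1\setminus S_4(\ell)|\ll P^{-1/5}$ for small $\tau_4$.

For each $x\in B_1\cap(S_3(\ell)\cup S_4(\ell))$, independently choose a uniformly random $\ell$-path of the corresponding length, and take its lift. Choose the other lifts arbitrarily. Apply Lemma~\ref{L:consistent}(ii) to the pairs $(\pi,e\pi')$. It shows that the expected number of incompatible $M$-edges between vertices with random lifts, summed over $\ell$, is $O(V|\CP|^2)$.

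So we can choose the lifts in such a way that, for $\gg|\CP|$ primes $\ell$, only $O(P^{-1/5}V|\CP|^2)$ of the $M$-edges in $B_1$ are incompatible or have $\ell$ as a label. Select $\lceil\CL^3\rceil$ of these primes, and note that $\CL^3P^{-1/5}=o(1)$.
\end{proof}

Let $Q\geq\exp(\CL^3)$ be the product of the selected primes, and let $\kappa_x$ represent all the lifts at $x$. Put
$$
\hat g_x:=\sigma_{1/Q}(g_x\kappa_x).
$$
Call an edge in $B_1$ \emph{good} if it is compatible for every $\ell\mid Q$. For a good edge, \eqref{E:edge} and \eqref{E:compatible} give
\begin{equation}\label{E:lifted}
\hat g_x=(\sigma_{1/Q}\ve)\,\phi(\sigma_{q/p}\hat g_{x'})\,\sigma_{1/p}\hat\lambda,
\end{equation}
where $\hat\lambda$ has bounded denominator.

\subsubsection{Closed walks}

\begin{lemma}\label{L:walks}
There is $B'\subset B_1$, with $|B'|\gg c'$, such that for every $x\in B'$
$$
\hat g_x=(\sigma_{1/Q}\alpha_x)\,\beta_x.
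$$
Here $\alpha_x\in\bP$ has coefficients of size $\Xi^{O(1)}$, and $\beta_x\in\bP$ has denominator $\Xi^{O(1)}$.
\end{lemma}

\begin{proof}
Put $m:=\lceil\CL\rceil$. Let $B'$ consist of the vertices lying on a closed walk of at most $2m$ good edges whose ratio $r:=\prod q_i/p_i$ is not $1$.

Suppose that $B_1\setminus B'$ spans $\gg V|\CP|^2$ good edges. It then contains a subgraph in which each vertex has $\gg|\CP|^2$ good edges. From one vertex there are at least $(c_2|\CP|^2)^m$ label sequences of walks of length $m$ with all labels distinct, for a fixed $c_2>0$. Each ratio arises from at most $m!^2$ of them. So there are more than $N$ ratios, and two walks with different ratios have the same endpoint. Together they form a closed walk of the excluded kind. Thus almost all good edges meet $B'$, and $|B'|\gg c'$.

Let $x\in B'$. Call a map $\alpha$ \emph{slow} if $\sigma_Q\alpha$ has coefficients of size $\Xi^{O(1)}$. Call it \emph{rational} if it has denominator $\Xi^{O(1)}$. Compose \eqref{E:lifted} around the closed walk. We obtain
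$$
\hat g_x=\ve\,\phi(\sigma_r\hat g_x)\,\lambda,
$$
where $\ve$ is slow, $\lambda$ is rational, and $r,\phi$ have height $\Xi^{O(1)}$. Indeed, each original $\ve$ has coefficients $N^{O(1)}$, we have $(2P)^{2m}\leq\Xi$, and the Baker--Campbell--Hausdorff formula has bounded degree however many factors there are. Moreover, the denominators of $d\phi^{\pm1}$ involve only bounded primes.

Since $\hat g_x(0)=g_x(0)$ is bounded, $\gamma:=\lambda(0)$ has height $\Xi^{O(1)}$. Let $\bP_0:=\{h\in\bP\colon h(0)=1\}$. Then $h:=\hat g_x(0)^{-1}\hat g_x$ satisfies
\begin{equation}\label{E:fixed}
h=\ve_1\,\Theta(h)\,\lambda_1,\qquad\Theta(h):=\gamma^{-1}\phi(\sigma_rh)\gamma,
\end{equation}
with $\ve_1\in\bP_0$ slow and $\lambda_1\in\bP_0$ rational.

Conjugation acts trivially on the lower central quotients of $G$. So the eigenvalues of $d\Theta$ have the form $r^j\zeta$, where $j\geq1$ and $\zeta$ is an eigenvalue of $d\phi$. The ratio $r$ has nonzero valuation at some prime of $\CP$, and $\zeta$ is a unit there. Hence $1-d\Theta$ is invertible, and its inverse has height $\Xi^{O(1)}$.

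It follows that, for any $b,b'\in\bP_0$, the equation $h=b\,\Theta(h)\,b'$ has a unique solution in $\bP_0$. Indeed, in logarithmic coordinates it reads
$$
(1-d\Theta)\log h=\log b+\log b'+\text{commutators},
$$
and it is solved successively along the lower central series of $\bP_0$. The solution is a polynomial of bounded degree in $\log b$ and $\log b'$, with rational coefficients of height $\Xi^{O(1)}$.

Solve $\alpha=\ve_1\Theta(\alpha)$ and $\beta=\Theta(\beta)\lambda_1$. Then $\beta$ is rational. Since $\Theta$ commutes with $\sigma_Q$, the map $\alpha$ is slow. The product $\alpha\beta$ solves \eqref{E:fixed}, so $h=\alpha\beta$.
\end{proof}

\subsubsection{End of the proof}
Suppose first that $G$ is trivial. Then $\varphi_B(n)=f(\log n,n)$, where $f$ is constant in $v$ on each window and has period $b_0$. Apply Lemma~\ref{L:spectral}. Sums may be replaced by integrals because $L/P\to\infty$. We find that $D_P\varphi_B$ is within $o(1)$ of $S_Pf^\circ(\log n,n)$. The function $S_Pf^\circ$ has period $b_0$ and a bounded Lipschitz constant in $v$. Hence $D_P\varphi\in\CM$.

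Now let $G$ be nontrivial. We show that $D_P\varphi=0$. Fix $\delta>0$, and suppose that $\|D_P\varphi_B\|_Y>\delta$. Expand the square as a sum over links. By Lemmas~\ref{L:corr}(ii) and~\ref{L:consistent}(i), we have $e(B,B)\geq c$ for some $M_0$ and $c>0$ depending only on $\delta$ and the fixed data of $\varphi$.

Fix $\eta>0$, and then a large $M$. Lemmas~\ref{L:simultaneous} and~\ref{L:walks} give $B'\subset B$ with $|B'|\geq c''$, where $c''>0$ does not depend on $\eta$ or $M$. Define
$$
\hat\varphi(n):=\one_{n\equiv Qa_0\,(b_0)}\sum_{x\in B'}\one_{QI_x}(n)\,\Psi(\hat g_x(n)\Gamma),
$$
so that $\hat\varphi(Qn)=\varphi_{B'}(n)$. Compare averages over $\Z$ and over $Q\Z$, one link at a time, as in Proposition~\ref{P:normal}. On good edges use \eqref{E:lifted} and Lemma~\ref{L:corr}(i). On links that are not $M$-edges use Lemma~\ref{L:corr}(ii). This gives
\begin{equation}\label{E:isometry}
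\|D_P\varphi_{B'}\|_Y^2=\|D_P\hat\varphi\|_{QY}^2+O(\eta)+o(1).
\end{equation}

For $e^v\in I_x$ with $x\in B'$, put
$$
f(v,a):=\one_{a\equiv Qa_0\,(b_0)}\,\Psi\big(\alpha_x(e^v)\beta_x(a)\Gamma\big),
$$
and put $f:=0$ elsewhere. On the window $x$ this has a period $q_x\leq\Xi^{O(1)}$ in $a$, and it satisfies the hypotheses of Lemma~\ref{L:spectral}. Also $\hat\varphi(n)=f(\log(n/Q),n)$. Since $Q$ exceeds every fixed power of $\Xi$, after expanding the square we may replace the sum over $n$ by an integral over $v$ and $a$. Thus
$$
\|D_P\hat\varphi\|_{QY}^2\ll\|S_Pf^\circ\|_2^2+o(1)=\int f\,\overline W+o(1),\qquad W:=S_P^*S_Pf^\circ.
$$

The function $W$ is bounded, invariant under $\hZ^\times$, and has a bounded Lipschitz constant in $v$. On the window $x$ we may therefore freeze $v$ and take the conditional expectation modulo $q_x$. This gives a bounded, $\hZ^\times$-invariant function $W_x$ of period $q_x$. Up to $o(1)$, the mean of $f\overline W$ on that window is
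$$
\E_{n\in QI_x}\,\hat\varphi(n)\overline{W_x(n)}.
$$
This is $o(1)$ by Lemma~\ref{L:units}. Indeed, $\hat\varphi$ does not correlate with a function of small Gowers norm. It does not correlate with a function of bounded period either, because $\hat g_x$ is generic and $\int\Psi=0$.

By \eqref{E:isometry}, for small $\eta$ we have $\|D_P\varphi_{B'}\|_Y\leq\delta c''$. Remove $B'$ from $B$, and repeat as long as $\|D_P\varphi_B\|_Y>\delta$. There are $O(1/c'')$ steps, so the original norm is $O(\delta)$. Since $\delta$ was arbitrary, $D_P\varphi=0$. \qed

\section{Proof of Theorems~\ref{T:TV}, \ref{T:stable}, and \ref{T:Sarnak}}

\subsection{Proof of Theorem~\ref{T:stable}(i)}
We may assume that $k\geq2$ and $0\leq h_i\leq h$. Put $f_i(n):=F_i(n/p)$ if $n$ has a prime factor $p\leq z$, and $f_i(n):=0$ otherwise. These functions are well defined and $z$-stable, and $f_1(4n)=F_1(2n)$ is aperiodic. By \eqref{E:dilate}, for every polylogarithmic prime $p$ the correlation in question equals
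\begin{equation}\label{E:coupled}
\lE_n\,p\one_{p\mid n}\,\one_{n\equiv pa\,(q)}\prod_{i=1}^kf_i(n+ph_i)+o(1).
\end{equation}
We remove the factor $p\one_{p\mid n}$ by the argument of \cite{Tao16}.

Fix $\ve>0$, and round the values of the $f_i$ to a fixed finite set, with error $\ve$. Regard $n$ as a random variable. Let $Z_j$ record $n\bmod q$ and the values of all the $f_i$ on $(n,n+(2h+1)2^j]$. Let $R_j$ record $n\bmod p$ for $2^j<p\leq2^{j+1}$. We use the indices with $\CL^\theta\leq2^j\leq\CL^{1/3}$. Since $n\geq\exp(\sqrt\CL)$, these residues are uniform and independent, and all the laws are translation invariant, up to errors $O(\exp(-\sqrt\CL/2))$. Such errors are negligible below.

Write $\mathsf H$ for entropy and $\mathsf I$ for mutual information. The variable $Z_{j+1}$ is determined by two translates of $Z_j$. Hence
$$
\frac{\mathsf H(Z_{j+1}\mid R_{\leq j})}{2^{j+1}}\leq\frac{\mathsf H(Z_j\mid R_{<j})}{2^j}-\frac{\mathsf I(Z_j;R_j\mid R_{<j})}{2^j}.
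$$
So $\sum_j2^{-j}\,\mathsf I(Z_j;R_j\mid R_{<j})=O_\ve(1)$, whereas $\sum_j1/j=\log(1/(3\theta))+o(1)$. For small $\theta$, some $j$ satisfies $\mathsf I(Z_j;R_j\mid R_{<j})\leq\ve^22^j/j$. Put $P:=2^j$. The independence of the residues gives
$$
\E_{p\in\CP}\,\mathsf I(Z_j;\,n\bmod p)\ll\ve^2.
$$

Average the integrand of \eqref{E:coupled} over the translates $n+1,\ldots,n+P$. The result is a bounded function of $Z_j$ and $n\bmod p$. By Pinsker's inequality we may replace $n\bmod p$ by an independent uniform residue, with average error $O(\ve)$. So the correlation is
$$
\E_{p\in\CP}\,\lE_n\,\one_{n\equiv pa\,(q)}\prod_{i=1}^kf_i(n+ph_i)+O(\ve)+o(1),
$$
where we have returned to the unrounded functions. Split $p$ into classes modulo $q$, and absorb the periodic factor into $f_2$. The main term is $o(1)$ by Lemma~\ref{L:vN} and Theorem~\ref{T:structure} for $f_1$. \qed

\subsection{Proof of Theorem~\ref{T:stable}(ii)}
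We may assume $C\geq1$. By Dirichlet's theorem there is $t$ with $\CL\leq t\leq N^{o(1)}$ and $|p^{it}-1|\leq1/\CL$ for all $p\leq\sqrt\CL$. Put
$$
f(n):=(n_{(1,z]})^{-it},\qquad F(n):=n^{it}f(n).
$$
Then $F$ is $z$-stable. Fix $\ve>0$, and apply Lemma~\ref{L:Kubilius} with $u$ large and $W$ highly divisible. In each fixed residue class, $f$ has asymptotically the same mean on all intervals of length $N^{\ve/2}$. For $n\geq N^\ve$ the factor $n^{it}$ is nearly constant on these intervals. Since $t\to\infty$, it follows that $F$ is aperiodic.

Put $m_p:=\E\,p^{-it\xi_p}$, so that $|m_p-1|\leq|p^{it}-1|/(p-1)$. The same lemma gives
$$
\lE_nF(n)\overline{F(n+1)}=\lE_nf(n)\overline{f(n+1)}+o(1)=\prod_{p\leq z}(2\operatorname{Re}m_p-1)+o(1).
$$
The primes $p\leq\sqrt\CL$ contribute $1+o(1)$ to the product. The others contribute at least
$$
\prod_{\sqrt\CL<p\leq\CL^C}\Big(1-\frac4{p-1}\Big)\gg C^{-4}.
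$$
So the correlation does not tend to zero. \qed

\subsection{Proof of Theorem~\ref{T:Sarnak}}
Assume $|g|\leq1$ and fix $0<\ve<1$. For fixed $m\leq H$ and $c\in\UU^H$, expand
$$
\lE_n\Big|\sum_{h\leq H}c_hF(n+h)\Big|^{2m}.
$$
By Theorem~\ref{T:stable}(i), every term in which some $h$ occurs exactly once is $o(1)$. There are at most $\binom Hmm^{2m}\leq(eHm)^m$ other terms. Take $m=\lfloor\ve^2H/e^2\rfloor$. Then the inner sum exceeds $\ve H$ with probability at most $e^{-m}+o(1)$.

Since the entropy is zero, the vectors $(g(R^hy))_{h\leq H}$, for $y\in Y$, lie within $\ve$ of a set of $e^{o(H)}$ vectors $c$. For large $H$, a union bound and translation invariance show that the supremum in the theorem is $O(\ve)+o(1)$. \qed

\subsection{Proof of Theorem~\ref{T:TV}}
For $j\in\Z$ and $s\in\Sigma$, let $s+j$ denote translation in the first coordinate.

In the Kubilius model, for any fixed $w$, the number of prime factors in $(w,z]$ is a sum of independent variables and includes unboundedly many Bernoulli steps. Its law therefore changes by $o(1)$ in total variation under translation by $1$. So $\nu$ is invariant up to $o(1)$ under bounded translations. It also changes by $o(1)$ if we omit from the model finitely many fixed primes and the primes exceeding $N^\ve$, for fixed $\ve$. In particular, by discarding $n\leq N^\ve$ and splitting the remaining range, we may assume that $T\leq N^{1/2}$.

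We first treat a single integer. Translation invariance of the law of $\Omega(n)$ goes back to Richter~\cite{Ri}.

\begin{lemma}\label{L:one}
Fix $a,q$. Uniformly for $N^{1/2}\leq x\leq N$, the law of $\an(n)$ on $\{n\leq x\colon n\equiv a\ (q)\}$ is within $o(1)$ of $\nu$ in total variation.
\end{lemma}

\begin{proof}
For $g\colon\Sigma\to\UU$, put $g^+(s):=g(s+1)$. Let $M_g(t,a)$ be the mean of $g(\an(n))$ over $n\leq t$ with $n\equiv a\ (q)$. Choose $y'=N^{o(1)}$ with $\log y'/\log y\to\infty$. For $(a,q)=1$ and $x/z\leq t\leq x$, the Tur\'an--Kubilius inequality gives
$$
M_g(t,a)=\Big(\sum_{y<p\leq y'}\frac1p\Big)^{-1}\sum_{y<p\leq y'}\frac1p\,M_{g^+}(t/p,\,ap^{-1})+o(1).
$$
The function $M_{g^+}$ is Lipschitz in $\log t$, up to $o(1)$. By the prime number theorem in progressions, we may replace $\log p$ by a variable with density proportional to $1/v$, and $p\bmod q$ by an independent uniform unit. Translating $v$ by $O(\log z)$ changes its law by $o(1)$. So, up to $o(1)$, $M_g(t,a)$ is independent of $t$ and of the reduced class $a$.

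Let $\nu_x$ be the law for $q=1$. The same inequality, with the primes $p\leq z$, now shows that $\nu_x$ is invariant up to $o(1)$ under translation by $1$. Hence the multiples of any fixed integer also have law $\nu_x+o(1)$. By inclusion--exclusion so do the integers coprime to $q$, and therefore so does each reduced class. A general class is reduced to this case by dividing by $(a,q)$.

Finally, apply Lemma~\ref{L:Kubilius} with $H=1$ and $u$ large. The omitted primes change $\Omega$ by a tight amount. Therefore $\nu_x$ and $\nu$ are close after averaging over a long fixed range of translations. Both are asymptotically translation invariant, so they are close.
\end{proof}

We may assume that $k\geq2$, that $0\leq h_i\leq h$, and that $\Phi$ is real. Fix $\ve>0$. We will choose a large even $H$, and then a small $\eta>0$.

By the weak regularity lemma~\cite{FK}, we can write $\Phi=\Phi_0+\Phi_1$. Here $|\Phi_0|\leq1$, the function $\Phi_0$ is constant on products of cells of a partition of $\Sigma$ into $O_\eta(1)$ cells, and
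\begin{equation}\label{E:cut}
\Big|\int\Phi_1(s_1,\ldots,s_k)\prod_{i=1}^kg_i(s_i)\,d\nu^{\otimes k}\Big|\leq\eta\qquad\text{whenever }|g_i|\leq1.
\end{equation}
For each cell $C$, the function $\one_C(\an(n))-\nu(C)$ is $z$-stable, and it is aperiodic by Lemma~\ref{L:one}. So Theorem~\ref{T:stable}(i) proves the assertion for $\Phi_0$. It remains to show that
$$
\Delta:=\lE_n\,\one_{n\equiv a\,(q)}\,\Phi_1\big(\an(n+h_1),\ldots,\an(n+h_k)\big)
$$
is $O(\ve)+o(1)$.

\smallskip\noindent\emph{Step 1: repeating the bias.}
Put $W:=q(2H)!$. For a residue $b$ modulo $W$, let
$$
\mathcal E_b:=\big\{(j,d)\colon1\leq j\leq H/2,\ 1\leq d\leq\sqrt H,\ b+j\equiv ad\ (\mathrm{mod}\ qd)\big\}.
$$
This set has $E+O(\sqrt H)$ elements, where
$$
E:=\frac H{2q}\sum_{d\leq\sqrt H}\frac1d\asymp_qH\log H.
$$
For $\mathbf s\in\Sigma^H$ and $e=(j,d)\in\mathcal E_b$, define
$$
\Phi_e(\mathbf s):=\Phi_1\big(s_{j+dh_1}-\Omega(d),\ldots,s_{j+dh_k}-\Omega(d)\big),\qquad S_b:=\sum_{e\in\mathcal E_b}\Phi_e.
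$$
Since $\an(dm)=\an(m)+\Omega(d)$ for $d\leq z$, identity \eqref{E:dilate} gives
\begin{equation}\label{E:repeat}
\lE_n\,S_{n\bmod W}\big(\an(n+1),\ldots,\an(n+H)\big)=qE\Delta+o(1).
\end{equation}

\smallskip\noindent\emph{Step 2: independent data.}
Each set $\{j+dh_1,\ldots,j+dh_k\}$ shares two points with at most $k^4$ others. So $\mathcal E_b$ splits into $k^4+1$ classes, within which any two sets share at most one point.

Consider a nonempty product of distinct $\Phi_e$ from one class. Single out one factor and freeze the variables it does not involve. Each other factor then depends on at most one variable. By \eqref{E:cut} and the translation invariance of $\nu$, the product has integral $O_H(\eta)+o(1)$. This is the counting lemma for linear hypergraphs~\cite{KNRS}.

Take $\eta$ small in terms of $H$. For $|t|\leq1/4$ we obtain $\int\prod_e(1+t\Phi_e)\,d\nu^{\otimes H}\leq2$, the product being over one class. Now use $1+x\geq e^{x-x^2}$ for $|x|\leq1/2$, and Markov's inequality. Summing over the classes gives
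\begin{equation}\label{E:deviation}
\nu^{\otimes H}\big(|S_b|\geq\ve E\big)\ll_ke^{-cE},
\end{equation}
where $c>0$ depends only on $\ve$ and $k$.

\smallskip\noindent\emph{Step 3: comparison with the integers.}
Write $\an(n+j)=\an'(n+j)+r_j$. Here $r_j$ counts, with multiplicity, the prime factors of $n+j$ that divide $W$ or exceed $N^{1/(3H^3)}$. By Mertens' theorem, $\lE_nr_j\ll_q\log H$. So, outside an event of probability $O_q(1/\log H)$, we have $\sum_jr_j\leq H\log^2H$. The number of nonnegative integer vectors $\mathbf r$ with this property is at most $(e(1+\log^2H))^H$.

Condition on $n\equiv b\ (W)$, and apply Lemma~\ref{L:Kubilius} with $X=N^{1/3}$ and $u=H^3$. The law of $(\an'(n+j))_{j\leq H}$ is within $O(H^{-2})+o(1)$ of its law in the $\hZ$ model.

The latter law is $\nu^{\otimes H}+o(1)$. To see this, fix a large $w$. The valuations of the different $n+j$ at the primes $p>w$ are within $O(H^2/w)$ of being independent. The primes $p\leq w$ contribute an independent tight translation, which has no effect in the limit. Now let $w\to\infty$.

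Consider the set of $\mathbf s$ such that $|S_b(\mathbf s+\mathbf r)|\geq\ve E$ for at least one of the vectors $\mathbf r$ above. Its measure under $\nu^{\otimes H}$ is bounded by \eqref{E:deviation}, translation invariance, and a union bound. We conclude that the integrand in \eqref{E:repeat} has absolute value at least $\ve E$ with probability
$$
\ll_{k,q}\frac1{\log H}+\frac1{H^2}+\big(e(1+\log^2H)\big)^He^{-cE}+o(1).
$$
Since $E\asymp_qH\log H$, this is less than $\ve$ for large $H$. Also $|S_b|\ll E$ everywhere. So \eqref{E:repeat} gives $\Delta=O(\ve)+o(1)$, as required. \qed

\begin{proof}[Proof of Corollary~\ref{C:LLT}]
Apply Theorem~\ref{T:TV} to functions of the first coordinates, and identify the marginal by Lemma~\ref{L:one} with $x=N$. The difference between $\Omega(n)$ and the number of distinct prime factors of $n$ agrees with a periodic function outside a set of arbitrarily small density. The second assertion therefore follows by working in residue classes and using the translation invariance of $\nu$.
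\end{proof}

\end{document}
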